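\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\R{{\mathrm R}}
\def\W{{\mathrm W}}
\def\AAA{{\mathrm A}}
\def\BBB{{\mathrm B}}
\def\CCC{{\mathrm C}}
\def\SSS{{\mathrm S}}
\def\Ric{{\mathrm{Ric}}}
\def\Rm{{\mathrm{Rm}}}
\def\eps{\varepsilon}
\def\ww{{\mathbf w}}
\def\ac{{\mathbf a}}
\def\LL{{\mathcal L}}
\def\NN{{\mathcal N}}
\def\KK{{\mathcal K}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\tr}{tr}

\title[The Weyl Tensor at Singularities of the Ricci Flow]{The Weyl Tensor at the Singularities of the Four--Dimensional Ricci Flow}
\author{Claude}
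\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that at the singular time $T$ of a Ricci flow on a closed four--manifold, either the Weyl tensor stays bounded, or its largest eigenvalue $\lambda$ satisfies $\limsup_{t\to T}(T-t)\max\lambda\geq1/6$. The constant is sharp. The first case occurs exactly when the singularities are round points, necks or Bryant caps. In particular, the Weyl tensor is bounded along every flow with positive isotropic curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{The Evolution of the Weyl Tensor Near a Warped Product}

The curvature operator of an oriented Riemannian manifold $(M^4,g)$ splits along $\Lambda^2=\Lambda^+\oplus\Lambda^-$ as
$$
\Rm=\begin{pmatrix}\AAA&\BBB\\ \BBB^t&\CCC\end{pmatrix},\qquad \AAA=\W^++\frac{\R}{12},\qquad \CCC=\W^-+\frac{\R}{12}.
$$
Here $\W=\W^++\W^-$ is the Weyl tensor, $\R$ is the scalar curvature, and $\BBB$ represents the traceless Ricci tensor $\Ric^\circ$. Our signs are those of~\cite{CM}, and $\Rm$ is the identity on the unit sphere. We call $\lambda$ the largest eigenvalue of $\W$ on $\Lambda^2$. If the eigenvalues $\AAA_i$ and $\CCC_i$ are in increasing order, then
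$$
\min\{\AAA_1+\AAA_2,\ \CCC_1+\CCC_2\}=\R/6-\lambda,
$$
so {\em positive isotropic curvature} means $\lambda<\R/6$.

\medskip
{\em From now on $M$ is closed and connected, and $g(t)$ is a Ricci flow on a maximal interval $[0,T)$ with $T<+\infty$. Passing to a double cover, we assume in the proofs that $M$ is oriented.}
\medskip

Let $D_t$ be the time derivative in Uhlenbeck's frame and set $\square=D_t-\Delta$. By~\cite{H86}, $\square\Rm=2(\Rm^2+\Rm^\#)$, that is,
\begin{equation}\label{ham}
\square\AAA=2(\AAA^2+2\AAA^\#+\BBB\BBB^t),\qquad \square\BBB=2(\AAA\BBB+\BBB\CCC+2\BBB^\#),
\end{equation}
and symmetrically for $\CCC$, where $\#$ on a block denotes its cofactor matrix. Taking the traceless part,
\begin{equation}\label{weq}
\square\W^+=2\big((\W^+)^2+2(\W^+)^\#+Z\big),\qquad Z=(\BBB\BBB^t)^\circ ,
\end{equation}
and likewise for $\W^-$, with a source of the same norm. This is the four--dimensional form of the equation of Catino and Mantegazza~\cite{CM}. The source $Z$ vanishes exactly when the Ricci tensor has an eigenvalue of multiplicity at least three.

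In~\cite{CM} the singularities are studied under the {\em assumption} that $\W$ stays bounded. We determine when this assumption holds. By a {\em model} we mean the flow of the Bryant soliton or a quotient of the shrinking cylinder $\SS^3\times\RR$. The {\em dilation} of the flow at $(x,t)$ is the pointed flow rescaled so that $\R(x,t)=1$, with $t$ shifted to $0$.

\begin{teo}\label{main}
The following conditions are equivalent.
\begin{enumerate}
\item The Weyl tensor is bounded on $M\times[0,T)$.
\item $\limsup_{t\to T}\,(T-t)\max_M\lambda(\cdot,t)<1/6$.
\item $\lambda\leq\theta\R+C$ on $M\times[0,T)$, for some constants $\theta\in[0,1/6)$ and $C$.
\item Either the flow shrinks to a round point, or $|\Rm|\leq C(|\R|+1)$ and every sequence of dilations at points where $\R\to+\infty$ subconverges to a model.
\end{enumerate}
The constant $1/6$ is optimal in both (2) and (3).
\end{teo}

In this section we linearize the flow around a warped product, using only curvature quantities. In Section~\ref{s2} we deduce that the Weyl tensor is bounded on necks and caps. In Section~\ref{s3} we conclude the proof and compare the theorem with earlier work.

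\bigskip

Let $3K_1$ be the lowest eigenvalue of the Ricci tensor. Define $K_0$ by $\R=6(K_0+K_1)$, and put
$$
\beta=2(K_0-K_1),\qquad \xi=K_1/K_0 .
$$
Where this eigenvalue is simple, we choose a unit eigenvector $e=e_0$. Then the Ricci tensor and the Schouten tensor $\SSS=\Ric-\R g/6$ are
$$
\Ric=3K_1\,e\otimes e+(K_1+2K_0)g^\perp+V,\qquad \SSS=(K_0-\beta)\,e\otimes e+K_0g^\perp+V,
$$
with $V$ a traceless tensor on $e^\perp$. The indices $i,j,k,l$ refer to an orthonormal frame of $e^\perp$, while $p,q,r,s$ also take the value $0$. We set $\omega_p=\nabla_pe$ and write
$$
\omega_0=a,\qquad \omega_i=he_i+\vartheta_{ij}e_j,\qquad h=\tfrac13\dv e .
$$
On a warped product $dr^2+u^2g_{\SS^3}$ with $\beta>0$ the tensors $\W,V,\vartheta,a$ vanish, and
$$
K_0=(1-u'^2)/u^2,\qquad K_1=-u''/u,\qquad h=u'/u .
$$
We define symmetric traceless tensors on $e^\perp$ by
$$
E_{ij}=\W_{0i0j},\qquad \W_{0ijk}=\epsilon_{jkl}H_{il},\qquad P=E-V/2 .
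$$
Then $\W^\pm=E\pm H$, and we use the norm $|\W|^2=|E|^2+|H|^2$.

Tensors on $e^\perp$ are differentiated with the projected connection, and $\hat\square=\hat D_t-\hat\Delta$ is the corresponding heat operator. A prime is the derivative along $e$, and $\nabla^\perp$ is the derivative along $e^\perp$. We let $\rot H$ be the symmetric part of $\epsilon_{jkl}\nabla^\perp_kH_{il}$.

\medskip
{\em In the rest of this section the curvature and its derivatives are bounded, and $|V|\leq\beta/10$. We call $\ww$ the sum of the norms of $\W$, $V$ and their derivatives up to some fixed order, and $\ac$ the analogous sum for $a$. The symbol $O(X)$ denotes a term bounded by $C\beta^{-k}X$ for some fixed $k$.}
\medskip

The second Bianchi identity reads $\nabla_p\SSS_{qr}-\nabla_q\SSS_{pr}=-2\nabla_s\W_{pqrs}$, and we have $(\nabla_p\SSS)_{0i}=-((\beta+V)\omega_p)_i$. The components $(0,i,j)$, $(i,j,j)$ and $(i,0,0)$ of this identity give
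\begin{equation}\label{cod}
\vartheta=O(\ww),\quad K_0'=-\beta h+O(\ww),\quad \nabla^\perp K_0=O(\ww),\quad \nabla^\perp\beta=\beta a+O(\ww).
\end{equation}
In the Ricci identity $\nabla_p\nabla_ie_p-\nabla_i\dv e=\Ric_{0i}=0$, the left side is $-2\nabla_ih+O(\ww)$. Hence
\begin{equation}\label{cod2}
\nabla^\perp h=O(\ww).
\end{equation}

We write $\equiv$ for equality up to $O((\ww+\ac)^2)$. Expanding, the symmetric part of $\nabla_s\W_{0ijs}$ is $\equiv-E'-3hE+\rot H$. Therefore the symmetric part $\sigma$ of $\vartheta$ satisfies
\begin{equation}\label{shear}
\beta\sigma\equiv2P'+6hE-hV-2\rot H .
\end{equation}

For distinct $i,j,k$ we have $\R_{0i0i}=K_1+E_{ii}+V_{ii}/2$ and $\R_{jkjk}=K_0+E_{ii}-V_{ii}/2$. So, up to an isometry, $\BBB=\beta/4-V/2$, and
\begin{equation}\label{ZV}
Z=-\beta V/4+(V^2)^\circ/4,\qquad 2Z\equiv\beta(P-E).
\end{equation}
The full connection differs from the projected one by the infinitesimal rotations $\omega_p$. In $(\Delta\W)_{0i0j}$ these contribute the cross term $4h\rot H$, and the term $-6h^2E$, since the Casimir operator on traceless symmetric tensors is $6$. The Hodge star exchanges $E$ and $H$. Thus~\eqref{weq} becomes
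\begin{equation}\label{EH}
\hat\square E\equiv4h\rot H-6h^2E+\beta(P-E),\qquad \hat\square H\equiv4h\rot E-6h^2H .
\end{equation}

We turn to the equation $\square\Ric_{pq}=2\R_{prqs}\Ric_{rs}$. The components of the Laplacian are
\begin{align*}
(\Delta\Ric)_{ij}&=\hat\Delta\Ric_{ij}-\textstyle\sum_p\big(\omega_p\otimes(\beta+V)\omega_p+(\beta+V)\omega_p\otimes\omega_p\big)_{ij},\\
(\Delta\Ric)_{00}&=3\Delta K_1+2\beta|\omega|^2+O(\ww),\\
(\Delta\Ric)_{0i}&=-\big(\beta\dv\omega+2\omega(\nabla\beta)\big)_i+O(\ww).
\end{align*}
The traceless part of the $ij$ components of the equation is
$$
\hat\square V\equiv-4h\beta\sigma-2h^2V-2\beta E+4K_1V .
$$
We substitute~\eqref{shear} and combine with~\eqref{EH}. The terms in $\rot H$ cancel, leaving
\begin{equation}\label{Peq}
\hat\square P\equiv4hP'+2(K_0+K_1+h^2)P+4(h^2-K_1)E .
\end{equation}
The $00$ component and $\square\R=2|\Ric|^2$ give, up to $O(\ww+\ac)$,
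$$
\square K_1=2K_1^2+4K_0K_1+2\beta h^2,\qquad \square K_0=2K_1^2+4K_0^2-2\beta h^2 .
$$
We have $(D_t\Ric)_{0i}=-((\beta+V)D_te)_i$, and $\dv\omega=a'+2ha+O(\ww)$ by~\eqref{cod2}. So, by~\eqref{cod}, the $0i$ components give
\begin{equation}\label{et}
D_te=v+O(\ww),\qquad v=a'+(4h+2\beta'/\beta)\,a .
\end{equation}
Finally, we differentiate $a=\nabla_ee$ in time, using
$$
[D_t,\nabla_p]X_q=\Ric_{pr}\nabla_rX_q+(\nabla_q\Ric_{pr}-\nabla_r\Ric_{pq})X_r
$$
and $\nabla_i\Ric_{00}-\nabla_0\Ric_{0i}=\nabla_i\R/6+O(\ww)=-\beta a_i/2+O(\ww)$. We collect the outcome.

\begin{prop}\label{evol}
Under the above assumptions, equations~\eqref{cod}--\eqref{et} hold. Moreover
\begin{equation}\label{aeq}
\hat D_ta=v'+hv+(4K_1-K_0)a+O(\ww),
\end{equation}
and, where $K_0$ is bounded away from zero, the operator $\LL=\square-2\nabla\log K_0\cdot\nabla$ satisfies
\begin{equation}\label{xieq}
\LL\xi=\beta\xi^2+2\beta h^2(1+\xi)/K_0+O(\ww+\ac).
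\end{equation}
\end{prop}

The tensors $V$ and $a$ are not defined where $\beta=0$. We will control them through $Z$ and through the globally smooth field
\begin{equation}\label{Y}
Y=\tfrac34|\Ric^\circ|^2\,\nabla\R-(\Ric^\circ)^2(\nabla\R)=-\tfrac32\beta^3a+O(\ww).
\end{equation}
The second equality follows from $\nabla^\perp\R=-3\beta a+O(\ww)$. Both $Z$ and $Y$ vanish on the models.

We also need a classical spectral bound.

\begin{lem}\label{gap}
Suppose that the curvature tensor of a closed $n$--manifold is within $\delta$ of that of constant curvature $K$. Then every traceless symmetric $2$--tensor $U$ satisfies $\int|\nabla U|^2\geq(2K-C\delta)\int|U|^2$.
\end{lem}
\begin{proof}
Let $I=\nabla_iU_{jk}\nabla_jU_{ik}$. Comparing the symmetrization of $\nabla U$, and then $\nabla U$ itself, with their trace parts, we get
$$
|\nabla U|^2+2I\geq\frac4{n+2}|\dv U|^2,\qquad |\dv U|^2\leq\frac{(n+2)(n-1)}{2n}|\nabla U|^2 .
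$$
Integration by parts gives $\int I\leq\int|\dv U|^2-(nK-C\delta)\int|U|^2$. The three inequalities together prove the claim.
\end{proof}

\section{The Weyl Tensor on Necks and Caps}\label{s2}

Let $\rho:[0,T)\to[1,+\infty)$ be nondecreasing. We say that the flow is {\em modelled above the level $\rho$} if
\begin{itemize}
\item $|\Rm|\leq C(|\R|+\rho(t))$, and
\item every sequence of dilations at points where $\R/\rho(t)\to+\infty$ subconverges smoothly to a model.
\end{itemize}
The main estimate of the paper is the following.

\begin{prop}\label{key}
If the flow is modelled above the level $\rho$, then $|\W|\leq C\rho(t)$ and $|Z|\leq C\rho(t)(|\R|+\rho(t))$.
\end{prop}

We argue by contradiction. Fix $\gamma=9/16$ and a constant $C_0$ with $\R\geq-C_0/2$. Given a time $t_j$, let $\mu=\mu_j$ be the least number not smaller than $C_0\rho(t_j)$ such that
\begin{equation}\label{mu}
|\W|\leq\mu,\qquad |Z|\leq\mu(\R+\mu),\qquad |Y|\leq\mu^\gamma(\R+\mu)^{7/2-\gamma}\qquad\text{on }M\times[0,t_j].
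\end{equation}
If the proposition fails, we can choose $t_j$ with $\mu_j/\rho(t_j)\to+\infty$. Then equality holds somewhere in one of the inequalities~\eqref{mu}. We will show that this is impossible.

\medskip
{\em In the proof only times $t\leq t_j$ are considered, and $o(\cdot)$ refers to $j\to+\infty$. We write $m$ for the value of $\mu/\R$ at the centre of a dilation. Thus $m$ replaces $\mu$ in~\eqref{mu} after dilating.}
\medskip

The models give bounds for $|\nabla\R^{-1/2}|$ and $|\partial_t\R^{-1}|$ wherever $\R/\rho$ is large. With Shi's estimates in the remaining region, this yields $|\nabla\R|\leq C(|\R|+\rho(t_j))^{3/2}$. Hence the quantities $\W/\mu$, $Z/\mu^2$ and $Y/\mu^{7/2}$ are small where $\R/\mu$ is small. Where $\R$ is comparable with $\mu$ they tend to zero, since they vanish on the models. So for every fixed $m_0>0$,
\begin{equation}\label{low}
|\W|=o(\mu),\qquad|Z|=o(\mu^2),\qquad|Y|=o(\mu^{7/2})\qquad\text{where }\R\leq\mu/m_0 .
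\end{equation}
In particular, $m\to0$ at the points of equality in~\eqref{mu}.

On bounded regions of a dilation with $m\leq1$, all derivatives of the curvature are bounded. We interpolate between these bounds and~\eqref{mu} on each time slice, and use~\eqref{ZV} and~\eqref{Y}. Wherever $|V|\leq\beta/10$, this gives
\begin{equation}\label{err}
\ww=O(m^{19/20}),\qquad \ac=O(m^{11/20}).
\end{equation}
So the errors in~\eqref{EH} and~\eqref{Peq} are $O(m^{11/10})$, and the error in~\eqref{aeq} is $O(m^{19/20})$.

\subsection{The Estimate on the Necks}

On the cylinder $\xi=0$. On the Bryant soliton $\xi>0$, and $\xi$ is small only near infinity, where the soliton is asymptotically cylindrical. Hence $\xi\geq-o(1)$ where $\R\geq\mu$. Moreover, we can fix $\eta>0$ so that, for large $j$, the dilation at any point with $\R\geq\mu$ and $\xi\leq\eta$ is locally covered by a flow on $\SS^3\times[-100,100]$, $t\in[-1,0]$, as close to the shrinking cylinder as we need. We work on this cover.

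\begin{lem}\label{neck}
There is a constant $C$ such that, uniformly at the points with $\R\geq\mu$ and $\xi\leq\eta/2$,
$$
|\W|+|V|\leq\mu\big(C\hat\xi^{\,5/6}+o(1)\big).
$$
Here $\hat\xi$ is the supremum of $\max\{\xi,0\}$ on the backward parabolic neighbourhood of radius $\R^{-1/2}$.
\end{lem}
\begin{proof}
{\em Step 1: a local foliation.} Consider a dilation at a point with $\xi\leq\eta$ and $m$ small. In this step all relations hold, together with their derivatives, up to errors $Cm^{11/20}$.

By~\eqref{cod} and~\eqref{err}, the form $e^\flat$ is closed. As $H^1(\SS^3)=0$, Hodge theory on the cross sections gives a function $s$, vanishing at the centre, with $ds=e^\flat$ at time $0$. We keep $s$ fixed in time and call its level spheres {\em leaves}. By~\eqref{et} we have $\partial_te^\flat=-3K_1e^\flat$. So, by~\eqref{cod} and~\eqref{cod2}, at every time:
\begin{itemize}
\item the leaves are orthogonal to $e$ and equidistant;
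\item the functions $K_0,K_1,h$ are constant on each leaf;
\item each leaf is umbilic, with principal curvature $h$ and sectional curvature $K=K_0+h^2$.
\end{itemize}
Consequently, the average $\langle\cdot\rangle$ over the leaves commutes with $\LL$ and with the derivative along $e$, up to $Cm^{11/20}$ times the $C^2$ norm of the averaged function.

\smallskip
{\em Step 2: a differential inequality.} Put $Q=E-P/2$, $U=(P,Q,H)$, $\NN=\langle|U|^2\rangle$ and $\chi=h^2+\xi^2$. Since $\beta/2=K-h^2-K_1$, equations~\eqref{EH} and~\eqref{Peq} give
\begin{align*}
\hat\square P&\equiv4hP'+2(K+h^2)P+4(h^2-K_1)Q,\\
\hat\square Q&\equiv4h\rot H-2hP'-\beta Q+O\big((h^2+|K_1|)|U|\big),\\
\hat\square H&\equiv4h\rot E-6h^2H .
\end{align*}
Notice that the first line contains no term $K_1P$.

We compute $\LL|U|^2$ and average. The operator $\rot$ is self--adjoint on the leaves, so we can move it from $E$ to $H$. By~\eqref{cod}, the drift in $\LL$ is $O(h)$ along $e$. Hence
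\begin{multline*}
\LL\NN\leq\Big\langle-2|U'|^2-2|\nabla^\perp U|^2+4K|P|^2+C|h||U|\big(|U'|+|\nabla^\perp H|\big)\\
+Ch^2|U|^2+C|K_1||Q||U|\Big\rangle+Cm^{21/10}.
\end{multline*}
By Lemma~\ref{gap}, and up to errors of the same kind, the term $-2|\nabla^\perp P|^2$ cancels $4K|P|^2$, while $-2|\nabla^\perp Q|^2$ contributes at most $-4K|Q|^2$. Young's inequality then gives
$$
\LL\NN\leq-\tfrac85\langle|U'|^2\rangle+C\chi\NN+Cm^{21/10}.
$$
For $\eps\in(0,1)$ define the scale invariant quantity $F=(\NN/\mu^2+\eps^2)^{3/5}$. By~\eqref{mu}, it is bounded independently of $\eps$ and $j$. Since $|\NN'|^2\leq4\NN\langle|U'|^2\rangle$ up to errors, the gradient terms cancel in $\LL F$. We obtain
\begin{equation}\label{F}
\LL F\leq C_1\chi+C_\eps m^{1/10},
\end{equation}
with $C_1$ independent of $\eps$.

We compare $F$ with the barrier
$$
\Phi=\Lambda\xi+3\eps-(\mu/\R)^{1/20}.
$$
On our necks $\LL\R\geq\R^2/4$. So~\eqref{xieq} gives $\LL\Phi\geq c\Lambda\chi+cm^{1/20}-C\Lambda m^{1/10}$, with $c>0$. Fix $\Lambda$, independent of $\eps$, such that $c\Lambda\geq C_1$ and $\Lambda\eta/3\geq\sup F$. Then choose $m_0=m_0(\eps)$ so small that $(2m_0)^{1/20}\leq\eps$ and that $G=F-\langle\Phi\rangle$ satisfies
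\begin{equation}\label{G}
\LL G\leq-c'm^{1/20}\qquad\text{whenever }m\leq2m_0,
\end{equation}
for a fixed $c'>0$. We may still decrease $m_0$ below.

\smallskip
{\em Step 3: the maximum principle.} Call an immersed three--sphere $\Sigma$ in a time slice {\em admissible} if
\begin{itemize}
\item it lies in the region $\{\xi\leq\eta,\ \mu/\R\leq2m_0\}$;
\item its intrinsic diameter is at most $10\,\R^{-1/2}$;
\item its normal makes an angle at most $(\mu/\R)^{1/2}$ with $e$.
\end{itemize}
We define $G(\Sigma)$ by taking the averages over $\Sigma$. Every leaf contained in this region is admissible. Conversely, consider the foliation centred at a point of an admissible $\Sigma$. Then $\Sigma$ is a graph of $C^1$ size $Cm^{1/2}$ over the central leaf, so by~\eqref{err} the two values of $G$ differ by at most $m^{1/4}$.

We claim that $G(\Sigma)\leq0$ for every admissible $\Sigma$, if $j$ is large. This holds if $\xi\geq\eta/2$ somewhere on $\Sigma$, by the choice of $\Lambda$. It also holds if $\mu/\R\geq m_0$ somewhere on $\Sigma$. Indeed, in that case $F\leq\eps$ by~\eqref{low}, whereas $\Phi\geq2\eps-o(1)$.

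Suppose that the supremum $G^*$ is positive. As $\mu/\R$ has a positive lower bound for fixed $j$, there is an admissible $\Sigma$ with $G(\Sigma)>0$ and $G(\Sigma)\geq G^*-m^{1/4}$. It lies in $\{\xi<\eta/2,\ \mu/\R<m_0\}$. Dilate at a point of $\Sigma$. For some fixed $r_0>0$, all leaves with $|s|\leq r_0$ and $-r_0^2\leq t\leq0$ are admissible. So $G\leq G^*$ on them, while $G\geq G^*-2m^{1/4}$ on the central leaf.

It follows that $G-m^{1/8}(s^2-t)$ attains its maximum away from the parabolic boundary. There $\LL G\geq-Cm^{1/8}$, which contradicts~\eqref{G} for small $m_0$. This proves the claim.

\smallskip
{\em Step 4: the pointwise bound.} At points with $m\geq m_0$ the lemma follows from~\eqref{low}. At the other points, the claim gives $\NN^{1/2}\leq C\mu(\hat\xi+\eps)^{5/6}$ on all the nearby leaves. Now $U$ solves a linear parabolic system with bounded coefficients and a source of size $Cm^{11/10}$. The interior $L^2$ to $L^\infty$ estimate gives the same bound for $|U|$ at the centre. Since $\eps$ is arbitrary, the lemma follows.
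\end{proof}

\begin{cor}\label{cyl}
If dilations with $m\to0$ converge to a quotient of the cylinder, then $|\W|+|Z|=o(m)$ and $|Y|=o(m^\gamma)$ at the centre.
\end{cor}
\begin{proof}
The first assertion is Lemma~\ref{neck}. The coefficients of~\eqref{aeq} converge to those of
$$
\partial_ta=a''-a/u^2,\qquad u^2=6-4t .
$$
By~\eqref{mu} and~\eqref{Y}, we have $|a|\leq Cm^\gamma u^{1/8}$ on any fixed compact set for large $j$, with $C$ independent of the set.

Given $\eps>0$, choose $L'$ with $Cu^{1/8}\leq\eps u^{1/4}$ at $t=-L'$. Let $s$ be the height function of the cylinder. For small $\delta$, the function $\eps m^\gamma u^{1/4}(1+\delta s^2)$ is a strict supersolution on $[-L',0]$. It dominates $|a|$ at $t=-L'$, and also at $|s|=L$ if $L$ is large. The error in~\eqref{aeq} is $o(m^\gamma)$. So the maximum principle, applied along the integral curves of $e$, gives $|a|\leq\eps m^\gamma u^{1/4}$ at the centre. We conclude by~\eqref{Y}.
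\end{proof}

\subsection{Barriers on the Bryant Soliton}

The Bryant soliton is a metric $dr^2+u^2g_{\SS^3}$ on $\RR^4$ with $\Ric=\nabla^2f$, where $r$ is the distance from the tip. The functions $K_0,K_1,h,f'$ are positive for $r>0$, and $K_0\sim u^{-2}$ and $\xi\to0$ at infinity (see~\cite{Br} and~\cite[Chapter~1]{Ch}). Along the flow $\partial_tr=-f'$.

The soliton equation gives $f''=3K_1$, $hf'=K_1+2K_0$ and $\R'=-6K_1f'$. Hence
$$
K_0'=-\beta h,\qquad K_1'=\beta h-K_1f',\qquad (u^4\beta)'=2u^4K_1f'>0 .
$$
So $\xi<1$ for $r>0$, and $\beta/r^2$ has a positive limit at the tip.

Let $z=h^2/K_0$, and denote by a dot the derivative with respect to $\log u$. Then
$$
\dot\xi=2(1-\xi^2)-\xi(2+\xi)/z,\qquad \dot z=-2\xi(1+z).
$$
We have $\ddot\xi<0$ at every zero of $\dot\xi$, and $\dot\xi<0$ at points arbitrarily near the tip. So $\dot\xi<0$ everywhere. Similarly, $z-\xi/2$ is positive near the tip and has derivative $1-\xi>0$ at its zeros, so it stays positive. Therefore
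\begin{equation}\label{bry}
K_1<2h^2,\qquad 2(1-\xi^2)z<\xi(2+\xi).
\end{equation}
For large $r$ we have $u'=u(K_1+2K_0)/f'\leq C/u$, and then~\eqref{bry} gives $\xi\leq Cu^{-2}$.

By~\eqref{weq}, \eqref{ZV} and~\eqref{Peq}, the norms of $\W$ and $P$ satisfy, up to errors,
\begin{equation}\label{sys}
\begin{split}
\square|\W|&\leq\beta\,(|P|-|E|)\,|E|/|\W|,\\
\square|P|&\leq4h|P|'+2(K_0+K_1+h^2)|P|+4|h^2-K_1|\,|\W| .
\end{split}
\end{equation}
Let $\psi_\W,\psi_P$ be positive functions with $\psi_P\geq2\psi_\W$. At a point where $|\W|=\psi_\W$ and $|P|\leq\psi_P$, the first right side is at most $\beta(\psi_P-\psi_\W)$. So we call such a pair a {\em barrier} if
$$
\square\psi_\W>\beta(\psi_P-\psi_\W),\qquad \square\psi_P>4h\psi_P'+2(K_0+K_1+h^2)\psi_P+4|h^2-K_1|\psi_\W .
$$

Take $\varphi=u^{-3/2}$, so that $\square\varphi=(3K_0+\frac34h^2)\varphi$. For the pair $(\varphi/2,\varphi)$, the differences between the two sides of these inequalities are $\varphi$ times
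$$
\tfrac12K_0+K_1+\tfrac38h^2\qquad\text{and}\qquad K_0+\tfrac{19}4h^2-2K_1-2|h^2-K_1| .
$$
Both are at least $\frac38h^2$, because $K_1\leq K_0$ and $K_1<2h^2$.

For equation~\eqref{aeq} we take $a_*=\beta^{-2}u^{-15/4}$. It behaves like $r^{-31/4}$ at the tip and like $u^{1/4}$ at infinity. Put $\zeta=(\log\beta^2u^4)'=4K_1f'/\beta-4h$. By~\eqref{bry} we have $\zeta>4h\xi$, and so $f'\zeta>8K_1$. The corresponding $v$ in~\eqref{et} is $v_*=ha_*/4$, and a direct computation gives
$$
\frac{\partial_ta_*-v_*'-hv_*-(4K_1-K_0)a_*}{a_*}=f'\zeta+\frac{K_0}2-4K_1+\frac{h(4\zeta-h)}{16}>\frac{K_0}2+\frac{16\xi-1}{16}\,h^2 .
$$
The last expression is positive, since $z<1$ when $\xi<1/16$, by~\eqref{bry}. Near the tip it is comparable with $r^{-2}$.

At the tip, the leading parts of the operators acting on $|P|$ and $|a|$ are
$$
\partial_r^2+7r^{-1}\partial_r+2r^{-2}\qquad\text{and}\qquad \partial_r^2+9r^{-1}\partial_r .
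$$
So in some ball $\{r\leq r_1\}$, the powers $r^{-2},r^{-3}$ are strict supersolutions for the first, and $r^{-6},r^{-7}$ for the second. For a constant $C_2$ with $C_2r_1^{-6}>a_*(r_1)$, we define
$$
\psi_\W=\varphi/2,\qquad\psi_P=\varphi+\delta r^{-2},\qquad
\psi_a=\begin{cases}\min\{a_*,C_2r^{-6}\}&\text{if }r\leq r_1,\\ a_*&\text{if }r\geq r_1.\end{cases}
$$
We have proved the following.

\medskip
{\em For every $L$ there is $\delta\in(0,1)$ such that, on $\{0<r\leq L\}$, the pair $(\psi_\W,\psi_P)$ is a barrier and $\psi_a$ is a supersolution of~\eqref{aeq}, or locally the minimum of two. Each inequality holds with a margin of $c(L)r^{-2}$ times the corresponding function.}

\subsection{The Estimate on the Caps}

\begin{lem}\label{cap}
If dilations with $m\to0$ converge to the Bryant soliton, then $|\W|+|Z|=o(m)$ and $|Y|=o(m^\gamma)$ on compact sets.
\end{lem}
\begin{proof}
The tip is a nondegenerate maximum of $\R$. So the dilated flows have a nearby critical point $o_j(t)$ of $\R$, moving with speed $o(1)$. Let $r$ be the distance from it. We regard the barriers above as functions of this $r$.

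\smallskip
{\em Step 1: the Ricci tensor near the tip.} Let $S_0+S_1(x)+S_2(x)+\dots$ be the Taylor expansion of $\Ric^\circ$ at $o_j(t)$, in normal coordinates and a radially parallel frame. Then $S_0$ and $S_1$ tend to zero, and $S_2$ tends to a positive multiple of $|x|^2g/4-x\otimes x$. We claim that
$$
\ell=|S_0|^{1/2}+|S_1|\leq Cm^{1/4}.
$$

If not, along a subsequence $\ell^{-2}\Ric^\circ(\ell x)$ converges to a polynomial, again written $S_0+S_1+S_2$, with $(S_0,S_1)\neq0$. Its $Z$ vanishes identically, because $|Z|\leq Cm=o(\ell^4)$. Also $\dv S_1=0$, because $\dv\Ric^\circ=\nabla\R/4$ vanishes at $o_j(t)$.

By~\eqref{ZV}, the differential of $Z$ at $S_2(x)$ is a nonzero multiple of the traceless part of the restriction to $x^\perp$. So the cubic terms of $Z$ show that $S_1(x)$ is a multiple of the metric on $x^\perp$, for every $x$. This condition is $O(4)$--invariant. The space $\RR^4\otimes\mathrm{Sym}^2_\circ\RR^4$ is the sum of three inequivalent irreducible modules. The condition fails on two of them, which contain $\nabla^2(x_1x_2x_3)$ and $x_1\,e_2\odot e_3-x_2\,e_1\odot e_3$ respectively. The third is $\RR^4$, and on it the divergence is injective. Thus $S_1=0$. The quadratic terms of $Z$ now show that $S_0$ is a multiple of the metric on every hyperplane, so $S_0=0$. This contradiction proves the claim.

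Put $r_*=m^\nu$, with a small $\nu\in(0,1/4)$. By the claim, for $r_*\leq r\leq1$ the tensor $\Ric^\circ$ equals $S_2$ up to an error $(o(1)+Cr)r^2$, with the corresponding bounds for its derivatives. Hence, on $\{r_*\leq r\leq L\}$, the following facts hold for large $j$.
\begin{itemize}
\item We have $|V|\leq\beta/10$, and $\beta$ is comparable with $r^2$.
\item The coefficients of~\eqref{sys} and~\eqref{aeq} differ from those of the soliton by less than the margins of the barriers allow. Near the tip this follows from the expansion, and elsewhere from smooth convergence.
\item The errors in~\eqref{sys} are $o(m)$ and the error in~\eqref{aeq} is $o(m^\gamma)$. This follows from~\eqref{err}, once $\nu$ is small in terms of the exponent $k$.
\end{itemize}

\smallskip
{\em Step 2: comparison.} Fix $\eps>0$. At $r=L$, Lemma~\ref{neck} and the bound $\xi\leq Cu^{-2}$ give $|\W|+|P|\leq Cmu^{-5/3}$, while~\eqref{mu} gives $|a|\leq Cm^\gamma u^{1/8}$. These hold on any fixed time interval for large $j$, with $C$ independent of $L$. So we can fix $L$ so large that, at $r=L$,
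$$
|\W|<\eps m\psi_\W,\qquad |P|<\eps m\psi_P,\qquad |a|<\eps m^\gamma\psi_a .
$$
On the whole region $\{r_*\leq r\leq L\}$, the bounds~\eqref{mu} give
$$
|\W|\leq m,\qquad |P|\leq Cmr^{-2},\qquad |a|\leq Cm^\gamma r^{-6}.
$$
Put $b(t)=\eps+C_3e^{-c(t+L')}$, where $C_3$ is large and $c>0$ is small, both depending on $L$. We claim that, for $t\in[-L',0]$ and large $j$,
\begin{equation}\label{comp}
|\W|\leq mb\psi_\W,\qquad |P|\leq m\big(b\psi_P+C_3r_*r^{-3}\big),\qquad |a|\leq m^\gamma\big(b\psi_a+C_3r_*r^{-7}\big).
\end{equation}
These inequalities hold strictly at $t=-L'$, at $r=L$ and at $r=r_*$. The time derivative of $b$ is absorbed by the margins. The terms containing $r_*$ are supersolutions near the tip and tend to zero elsewhere. Their contribution to the inequality for $|\W|$ is at most $Cmr_*/r$, which is also absorbed by the margin. So the maximum principle proves~\eqref{comp}.

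Choose $L'$ so large that $b\leq2\eps$ on $[-L'/2,0]$. On any ball fixed in advance, \eqref{comp}, \eqref{ZV} and~\eqref{Y} then give
\begin{equation}\label{out}
|Z|\leq C\eps m,\qquad |Y|\leq C\eps m^\gamma\qquad\text{where }r\geq r_{**}=C_3r_*/\eps,
\end{equation}
with $C$ independent of $\eps$.

\smallskip
{\em Step 3: the tip.} On polynomials of degree at most $N$, the supremum norms on a ball and on a surrounding annulus are equivalent. By Taylor's formula,
$$
\sup_{r\leq r_{**}}|Z|\leq C_N\sup_{r_{**}\leq r\leq2r_{**}}|Z|+C_Nr_{**}^{N+1},
$$
and the same holds for $Y$. Taking $\nu(N+1)>1$, we see that~\eqref{out} holds up to the tip. As $\eps$ is arbitrary, $Z=o(m)$ and $Y=o(m^\gamma)$.

Finally, \eqref{comp} shows that $\W/m\to0$ away from the tip. By~\eqref{weq}, the bounded tensors $\W/m$ solve a heat equation with bounded source, so they are equicontinuous. Hence $\W/m\to0$ near the tip too.
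\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Dilate at the points of equality in~\eqref{mu}. By~\eqref{low} we have $m\to0$, so a subsequence converges to a model. Corollary~\ref{cyl} and Lemma~\ref{cap} show that all three inequalities~\eqref{mu} are strict at the centre for large $j$. This is a contradiction.
\end{proof}

\subsection{Round Points}

\begin{lem}\label{round}
If the flow shrinks to a round point, then $\W$ is bounded and $|Z|\leq C(|\R|+1)$.
\end{lem}
\begin{proof}
The curvature operator is $K(1+o(1))$ times the identity, where $K=1/(6(T-t))$. By~\eqref{ham}, $\square\BBB=4K\BBB+o(K|\BBB|)$. By Lemma~\ref{gap} applied to $\Ric^\circ$, the mean value $I$ of $|\BBB|^2$ on $M$ satisfies $dI/dt\leq(8-4+o(1))KI$. Interior estimates then give $|\BBB|^2\leq C(T-t)^{-3/4}$.

By~\eqref{weq}, $\square|\W|\leq C|\W|^2+C(T-t)^{-3/4}$. Since $|\W|=o(K)$, the maximum principle first gives $|\W|\leq C(T-t)^{-1/4}$. The right side is then integrable in time, so $\W$ is bounded.
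\end{proof}

\section{Singularities of the Ricci Flow Below the Threshold $1/6$}\label{s3}

It remains to show that the flow is modelled under conditions (2) and (3) of Theorem~\ref{main}. We start with an estimate of Hamilton--Ivey type. It is a finite time version of a theorem of H.-D.~Cao and Xie~\cite{CX}, by which ancient four--dimensional flows with nonnegative isotropic curvature have $\Rm\geq0$. The idea of projecting $\BBB$, and the algebra in the last step of the proof, are theirs.

\begin{lem}\label{pinch}
Suppose that $\lambda\leq\R/6+\rho(t)$, with $\rho\geq1$ nondecreasing. Then $|\Rm|\leq C(|\R|+\rho(t))$, and $\Rm\geq-\eps|\R|-C_\eps\rho(t)$ for every $\eps>0$.
\end{lem}
\begin{proof}
A dot now denotes the derivative along the ODE $\dot\Rm=2(\Rm^2+\Rm^\#)$. Multiplying $\rho$ by a constant, we may assume $|\Rm|<\rho$ at $t=0$. Put $\tau=\tr\AAA=\R/4$, so that $\dot\tau=2(\tau^2+|\BBB|^2)$. We apply the maximum principle on each interval $[0,t_1]$, with the constant $\rho=\rho(t_1)$.

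If $\AAA_1=-\rho$, then $\AAA_2\geq0$, so $\dot\AAA_1>0$. Thus $\AAA\geq-\rho$, and likewise $\CCC\geq-\rho$. The inequality $|\BBB|\leq C_4(\tau+4\rho)$ is preserved for large $C_4$. Indeed, in the equality case the derivative of the left side is at most $C|\BBB|^2$, and that of the right side is at least $2C_4|\BBB|^2$. This proves the first assertion.

Let $\KK$ be the compact set of limits of $\Rm/\tau$ along sequences of points with $\tau/\rho(t)\to+\infty$. On $\KK$ we have $\tau=1$ and $\AAA,\CCC\geq0$. We must show that every element of $\KK$ is nonnegative.

For $k\geq1$, let $d_k$ be the distance from the cone of nonnegative symmetric operators on $\Lambda^2$, in the norm $(k|\AAA|^2+|\BBB|^2+k|\CCC|^2)^{1/2}$. It is convex, and $C^1$ where it is positive. On $\KK$, as $k\to+\infty$, it increases to the distance of $\BBB$ from the set $\{\AAA^{1/2}X\CCC^{1/2}:X^tX\leq1\}$. This limit is continuous, so the convergence is uniform by Dini's theorem. Suppose that $\eps_k=\max_\KK d_k$ is positive.

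We claim that $\dot d_k\geq\eps_k\dot\tau$ at some maximum point of $d_k$ in $\KK$. Otherwise, by compactness, there is $\eps\in(0,\eps_k)$ such that $\dot d_k<\eps\dot\tau$ for all operators near $\KK$ with $\tau=1$ and $d_k\geq\eps$. Then the inequality $d_k<\eps\tau+C'\rho$ is preserved for a large $C'$ independent of $t_1$, because $\tau/\rho$ is large at a first point of equality. This gives $\eps_k\leq\eps$, a contradiction.

At such a maximum point, let $\Rm_*\geq0$ be the nearest operator. Let $\AAA_0,N,\CCC_0$ be the blocks of $\Rm-\Rm_*$, and put
$$
\Theta=-\begin{pmatrix}k\AAA_0&N/2\\N^t/2&k\CCC_0\end{pmatrix}.
$$
Then $\Theta\geq0$ and $\Theta\Rm_*=0$, which imply $\langle N,\BBB_*\rangle\geq0$. The claim reads
\begin{equation}\label{th}
-\tr\Theta(\Rm^2+\Rm^\#)\geq d_k^2\,(1+|\BBB|^2).
\end{equation}
Moreover, $k(|\AAA_0|^2+|\CCC_0|^2)\leq2(d_k^2-d_{k/2}^2)\to0$.

Let $n_i$ be the singular values of $N$. Since $\Theta\geq0$ and $\Rm_*^\#\geq0$, we have, as $k\to+\infty$,
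\begin{align*}
\tr\Theta\Rm^2&=\tr\Theta(\Rm-\Rm_*)^2\geq\textstyle\sum n_i^3-o(1),\\
-\tr\Theta\Rm^\#&\leq2\langle N,\BBB^\#-\BBB_*^\#\rangle+o(1)=4\langle N^\#,\bar\BBB\rangle+o(1),\qquad \bar\BBB=\BBB_*+N/2 .
\end{align*}
We pass to a subsequential limit, in which $d=|N|>0$, and put $X=2N^\#/d^2$. We have $\sum n_i^3\geq d^3/\sqrt3$, and $|\BBB|>|\bar\BBB|$ because $\langle N,\BBB_*\rangle\geq0$. So~\eqref{th} yields $2\langle X,\bar\BBB\rangle-d/\sqrt3>1+|\bar\BBB|^2$, that is,
\begin{equation}\label{last}
|X|^2-1-|X-\bar\BBB|^2>d/\sqrt3 .
\end{equation}

Choose oriented bases in which $N=\pm d\,\mathrm{diag}(x_i)$ with $x_i\geq0$, so that $X=2\,\mathrm{diag}(x_jx_l)$. By~\eqref{last}, $1<|X|\leq\tr X\leq2$. Schur's inequality $\sum x_i^2(x_i-x_j)(x_i-x_l)\geq0$ says that $3(|X|^2-1)\leq(\tr X-1)^2$. Also $\tr\BBB_*\leq1$, because $\Rm_*\geq0$. Therefore
$$
|X|^2-1\leq y^2,\qquad\text{where }y=\min\{|X-\BBB_*|,\,1/\sqrt3\}.
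$$
As $|X-\bar\BBB|\geq y-d/2$, the left side of~\eqref{last} is at most $yd\leq d/\sqrt3$. This contradiction proves the lemma.
\end{proof}

A {\em $\kappa$--solution} is a complete, nonflat, ancient flow with bounded nonnegative curvature operator, $\kappa$--noncollapsed at all scales. It is {\em uniformly PIC} if $\lambda\leq\theta\R$ for some $\theta<1/6$. We use the following three results.
\begin{itemize}
\item A noncompact, uniformly PIC $\kappa$--solution is a model (Brendle and Naff~\cite{BN}).
\item A compact, uniformly PIC $\kappa$--solution has positive curvature operator (\cite[Proposition~A.2]{BN} and~\cite[Section~3.1]{CTZ}). A closed four--dimensional flow with $\Rm>0$ shrinks to a round point~\cite{H86}.
\item For fixed $\kappa$, every sequence of dilations of $\kappa$--solutions subconverges to a complete ancient flow with $\Rm\geq0$. This is the part of~\cite[Theorem~11.7]{P} that is valid in all dimensions.
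\end{itemize}

\begin{prop}\label{cn}
Suppose that condition (2) or (3) of Theorem~\ref{main} holds, and that $\lambda\leq\R/6+\rho(t)$ with $\rho\geq1$ nondecreasing. Then the flow either shrinks to a round point or is modelled above the level $\rho$.
\end{prop}
\begin{proof}
Assume that the flow does not shrink to a round point. We first show that every $\kappa$--solution arising as a limit of dilations with $\R\to+\infty$ is a model. By the results above, it is enough to check that it is uniformly PIC. Under (3) this is clear.

Under (2), the limit satisfies $\lambda\leq\theta/|t|$ for $t<0$, with $\theta<1/6$. Its own dilations inherit this bound. If it is not uniformly PIC, they subconverge to a complete ancient flow with $\Rm\geq0$ such that, at the base point, $\R=1$ and, say, $\AAA_1+\AAA_2=0$. By~\eqref{ham} and the strong maximum principle, $\AAA_1+\AAA_2$ vanishes identically. Hence $\R\leq6\lambda\leq6\theta/|t|$. Since $\square\R=2|\Ric|^2\leq\R^2$, the maximum principle gives, for $s<t<0$,
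$$
\R(\cdot,t)\leq\frac{6\theta}{|s|}\Big(\frac{|s|}{|t|}\Big)^{6\theta}.
$$
Letting $s\to-\infty$, we find that the flow is flat, a contradiction.

The rest is Perelman's canonical neighbourhood argument~\cite[Theorem~12.1]{P}. It is detailed in~\cite[Section~52]{KL}, and carried out in dimension four in~\cite[Section~4]{CZ} and, with quotient necks, in~\cite{CTZ}. We recall it in order to check its hypotheses.

Fix a small $\eps>0$. Call a point {\em good} if its dilation is $\eps$--close to a model on the parabolic neighbourhood of radius $1/\eps$. Suppose that there are bad points $(x_j,t_j)$ with $\R/\rho\to+\infty$. As $\rho$ is nondecreasing, we can choose them so that all points with $t\leq t_j$ and $\R\geq2\R(x_j,t_j)$ are good. The argument needs three facts about the dilations at $(x_j,t_j)$.
\begin{itemize}
\item They are $\kappa$--noncollapsed, by~\cite[Section~4]{P}.
\item All their local limits have $\Rm\geq0$, by Lemma~\ref{pinch}.
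\item Their points with $\R\geq2$ lie in necks or caps, and satisfy bounds for $|\nabla\R^{-1/2}|$ and $|\partial_t\R^{-1}|$.
\end{itemize}
If the curvature were unbounded at bounded distance, a minimizing geodesic would run through thinner and thinner necks. A further rescaling would produce a nonflat piece of a metric cone as the final slice of a flow with $\Rm\geq0$, which the strong maximum principle excludes. So the final time slices subconverge to a complete limit. Its curvature is bounded, since a complete nonnegatively curved manifold does not contain arbitrarily thin necks. The Harnack inequality and the distance distortion estimate extend the limit to all negative times.

The limit is therefore a $\kappa$--solution, hence a model, and $(x_j,t_j)$ is good for large $j$. This contradiction, the compactness of the family of pointed $\kappa$--noncollapsed models, and Lemma~\ref{pinch} prove the proposition.
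\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (1) implies (2) and (3). By Proposition~\ref{cn} with constant $\rho$, (3) implies (4). By Proposition~\ref{key} and Lemma~\ref{round}, (4) implies (1).

Assume (2). By Lemma~\ref{round}, we may suppose that the flow does not shrink to a round point. Put $\ell=-(\AAA_1+\AAA_2)$. Where $\ell>0$ we have $\R/6\leq\lambda$, hence $\AAA_3\leq\lambda+\R/12\leq3\lambda/2$. So~\eqref{ham} gives, in the barrier sense,
\begin{equation}\label{ell}
\square\ell\leq4\AAA_3\,\ell\leq6\lambda\,\ell\qquad\text{where }\ell>0 .
\end{equation}
The same holds for $-(\CCC_1+\CCC_2)$. By (2) and the maximum principle, $\lambda-\R/6\leq C(T-t)^{-\alpha}$ for some $\alpha\in(0,1)$.

Propositions~\ref{cn} and~\ref{key}, applied with $\rho=C(T-t)^{-\alpha}$, give $|\W|\leq C(T-t)^{-\alpha}$. So $\max_M\lambda$ is integrable in time, and~\eqref{ell} now shows that $\lambda-\R/6$ is bounded above. Applying the two propositions again, with constant $\rho$, we obtain (1).

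Finally, consider the product of a shrinking round $\SS^2$ with a flat torus. It has $\lambda=\R/6=1/(6(T-t))$, so $\W$ is unbounded. Hence $1/6$ is optimal in (2) and (3).
\end{proof}

\medskip
{\em In dimension four, the Weyl tensor either stays bounded or blows up at least at the Type~I rate. No intermediate rate occurs.}
\medskip

\begin{cor}\label{pic}
If $g(0)$ has positive isotropic curvature, then $|\W|\leq C$ and $|Z|\leq C(\R+1)$ on $M\times[0,T)$.
\end{cor}
\begin{proof}
By Hamilton~\cite[Section~B]{H97}, $\AAA_3\leq C(\AAA_1+1)$ and $\CCC_3\leq C(\CCC_1+1)$ along the flow. This gives condition (3), and hence (4). We conclude by Proposition~\ref{key} and Lemma~\ref{round}.
\end{proof}

Flows with bounded Weyl tensor were considered by Catino and Mantegazza~\cite{CM} and by Ma and Cheng~\cite{MC}. In~\cite{CM} their singularity models are analysed through Zhang's pinching estimate for $\W=0$~\cite{Z}. Given the later classification in~\cite{BN}, the implication from (1) to (4) is the expected completion of that analysis. The new content of Theorem~\ref{main} is that each of (2), (3) and (4) forces $\W$ to be bounded.

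For positive isotropic curvature, the works of Hamilton~\cite{H97}, Chen and Zhu~\cite{CZ}, and Brendle and Naff~\cite{BN} imply $|\W|=o(\R)$ as $\R\to+\infty$. Corollary~\ref{pic} improves this by a full power of $\R$. By~\eqref{ZV}, the bound on $Z$ also says that on necks three eigenvalues of the Ricci tensor agree up to a bounded error. This is a quantitative form of the rigidity of the Ricci eigenvalues found in~\cite{CM}.

The scheme of improving the symmetry on the necks and then propagating it into the caps is due to Brendle~\cite{B}, and was extended to higher dimensions in~\cite{BN}. There one gains a fixed factor at each step. Our argument requires the exact rate instead. Asymptotic rotational symmetry for a family of warped Berger neckpinches was proved by Isenberg, Knopf and Sesum~\cite{IKS}. In a different direction, X.~Cao~\cite{XC} controlled the traceless Ricci tensor by the Weyl tensor and the scalar curvature.

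\begin{rem}
Boundedness of $\W$ is a borderline phenomenon. On $\SS^3\times\RR$, the reaction term $2KP$ in~\eqref{Peq} exactly balances the spectral gap of Lemma~\ref{gap}. No logarithmic loss appears, because the remaining terms are quadratic in $h$ and $\xi$ and are dominated by the right side of~\eqref{xieq}.

On $\SS^{n-1}\times\RR$, the second spherical harmonics give a linearized solution whose Weyl tensor has size $(T-t)^{-(n-4)/(n-2)}$. This suggests that for $n\geq5$ the optimal bound under positive isotropic curvature is a positive power of $\R$. We do not prove this here.
\end{rem}

\end{document}
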